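\documentclass{article}
\usepackage[hidelinks]{hyperref}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}

\title{\textsc{Chromatic Index} on Permutation Graphs is Polynomial-Time Solvable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the chromatic index of a permutation graph can be computed in polynomial time. This decides the last open entry for permutation graphs in the table of Johnson's 1985 NP-completeness column. The same algorithm works for circular-arc graphs, for AT-free graphs, and whenever the layers of a breadth-first search have size linear in the maximum degree.
\end{abstract}

\section{Introduction}

The \emph{chromatic index} $\chi'(G)$ of a graph $G$ is the least number of matchings that partition its edges, and \textsc{Chromatic Index} is the problem of computing it. By Vizing's theorem~\cite{Vizing}, a simple graph of maximum degree $\Delta$ has chromatic index $\Delta$ or $\Delta+1$. Deciding which value occurs is NP-complete~\cite{Holyer}, even for comparability graphs~\cite{CaiEllis}.

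In 1985, Johnson~\cite{Johnson} tabulated the complexity of ten central problems on thirty graph classes. When de Figueiredo, de Melo, Sasaki and Silva~\cite{Revising} revised the table, two entries in the row of permutation graphs were still open: \textsc{MaxCut} and \textsc{Chromatic Index}. De Figueiredo, de Melo, Oliveira and Silva~\cite{Source} then proved that the first is NP-complete. The second lies in the column with the most open entries, among them those for circular-arc and proper circular-arc graphs.

A \emph{permutation graph} is the intersection graph of segments joining two parallel lines, and a \emph{circular-arc graph} is the intersection graph of arcs of a circle. A graph is \emph{AT-free} if it has no three pairwise non-adjacent vertices such that every two are joined by a path avoiding the neighborhood of the third. Permutation, interval, trapezoid and cocomparability graphs are all AT-free~\cite{COS}.

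Within these classes, the chromatic index has been determined for complete multipartite graphs~\cite{HR}, split-indifference graphs~\cite{OMS} and interval graphs of odd maximum degree~\cite{FMM}, among others. General methods are available at the two extremes of density. If $\Delta$ is bounded, then the graphs in these classes have bounded treewidth, and Bodlaender's algorithm~\cite{Bodlaender} applies. If $\Delta$ is a large enough fraction of the order $n$, then we are in the setting of the Overfull Conjecture of Chetwynd and Hilton~\cite{CH}; connected cographs, for instance, have $\Delta\ge n/2$. For this setting, see~\cite{PR,CKLOT,CMS} and the recent characterizations and polynomial-time algorithms of Chen, Folz and Shan~\cite{CFS}. A permutation graph, however, can have any maximum degree between these extremes. Our main result needs no assumption on the degrees.

\begin{theorem}\label{thm:main}
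\textsc{Chromatic Index} is polynomial-time solvable on permutation graphs. The same holds on AT-free graphs and on circular-arc graphs.
\end{theorem}

We use only one property of these classes. A \emph{layering} of $G$ is a partition of $V(G)$ into \emph{layers} $V_1,V_2,\ldots$ such that every edge lies within a layer or joins two consecutive layers. Its \emph{width} is the largest size of a layer.

\begin{theorem}\label{thm:layers}
For every fixed $c$, there is a deterministic polynomial-time algorithm that computes $\chi'(G)$, given a graph $G$ and a layering of width at most $c\,\Delta(G)$.
\end{theorem}

Two layers may be joined by $\Theta(\Delta^2)$ edges, so a dynamic program cannot record their colors. We show that it suffices to find an \emph{outline}. This is a coloring that is proper on a sparse set of edges, and is otherwise only required to use each color the right number of times on certain large sets of vertices. Our algorithm decides whether an outline exists. It returns the value of $\chi'(G)$ rather than a coloring, and the exponent of its running time is very large.

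The idea of recovering a coloring from such counts, and the word outline, come from Hilton's work on Latin squares~\cite{Hilton}. We also follow a scheme familiar from dense and pseudorandom graphs (see~\cite{PR,FJ}): color most edges after a random splitting, complete the color classes, and leave a regular bipartite graph for K\"onig's theorem. Counting colors by their behavior on a separator goes back to algorithms for bounded treewidth~\cite{Bodlaender,ZNN}.

Section~\ref{sec:prelim} fixes notation and lists the results we quote. Section~\ref{sec:blocks} makes the graph regular and divides it into well-connected blocks. Section~\ref{sec:outlines} introduces outlines, and Section~\ref{sec:lifting} turns an outline into a proper coloring. Section~\ref{sec:algorithm} gives the algorithm and proves Theorems~\ref{thm:main} and~\ref{thm:layers}. Section~\ref{sec:open} discusses circle graphs.

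\subsection{Preliminaries}\label{sec:prelim}

Graphs are simple unless we say otherwise. We identify a set $F$ of edges with the graph it spans, so $|F|$ is its number of edges and $d_F(v)$ is the degree of $v$ in it. An \emph{end} is an edge together with one of its endpoints. Two edges \emph{touch} if they share an endpoint. A \emph{$k$-coloring} is any map from the edges to $[k]=\{1,\ldots,k\}$, and it is \emph{proper} if touching edges get different colors. We write $x=y\pm z$ for $|x-y|\le z$.

We use the theorems of Hall, K\"onig and Vizing and the integral max-flow min-cut theorem~\cite{BM}, the inequalities of Markov, Chebyshev and Chernoff~\cite{AS}, and the following results.
\begin{itemize}
\item If $\chi'(F)\le s$, then $F$ splits into $s$ matchings whose sizes differ by at most one~\cite{McD72}.
\item If $r\le k/2$, then every $r\times r$ array filled from $[k]$, with no repetition in a row or column, extends to a Latin square of order $k$ (Ryser~\cite{Ryser}).
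\item For fixed $\theta>0$, a $\theta$-regular partition of a large graph, in the sense of Szemer\'edi, into at least $1/\theta$ and boundedly many parts can be found in polynomial time~\cite{ADLRY}.
\item \emph{Bounded differences}~\cite{McD89}. Suppose that a function of independent variables changes by at most $b_i$ when the $i$th variable changes. Then it deviates from its mean by $z$ or more with probability at most $2\exp(-2z^2/\sum b_i^2)$. For a function of a random permutation of $s$ objects that changes by at most $2$ under a transposition, the bound is $2\exp(-\Omega(z^2/s))$.
\item \emph{Local Lemma}~\cite{AS}. Suppose that each of finitely many events has probability at most $1/(4d)$ and is mutually independent of all but $d\ge1$ of the others. Then, with positive probability, none occurs.
\end{itemize}

Until the end of Section~\ref{sec:lifting}, the constants hidden in $O$, $\Omega$ and $\Theta$ depend only on the constant $c$ in the width of the layering. In particular, they do not depend on the parameters chosen in Section~\ref{sec:outlines}. The degree $k$ is assumed to be sufficiently large; small degrees are handled in Section~\ref{sec:algorithm}.

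\section{Layers and blocks}\label{sec:blocks}

We first check that our classes have narrow layerings.

\begin{lemma}\label{lem:bfs}
A connected AT-free or circular-arc graph of maximum degree $\Delta\ge1$ has a vertex whose breadth-first search layers have size at most $3\Delta$.
\end{lemma}

\begin{proof}
A connected AT-free graph has two vertices such that every path between them is dominating~\cite{COS}. Let $v_0v_1\ldots v_s$ be a shortest path between them. A vertex at distance $i\ge1$ from $v_0$ is adjacent to one of $v_{i-1},v_i,v_{i+1}$, which gives the bound.

In a circular-arc graph, start from any arc, and let $A_i$ be the union of the arcs at distance at most $i$. This is an arc or the whole circle. For $i\ge1$, the set $A_i\setminus A_{i-1}$ is covered by the two arcs that extend farthest from $A_{i-1}$ in the two directions. Every arc at distance $i+1$ meets one of these two, so there are at most $2\Delta$ such arcs.
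\end{proof}

The next gadget makes the graph regular. The new graph need not belong to the class we started from, but it keeps a narrow layering.

\begin{lemma}\label{lem:regular}
Given a graph $G$ of maximum degree $k$ and a layering of width at most $ck$, one can construct in polynomial time a $k$-regular graph $G^*$ with a layering of width $O(k)$, such that $\chi'(G^*)=k$ if and only if $\chi'(G)=k$.
\end{lemma}

\begin{proof}
Take two copies of $G$, and join each vertex $v$ to its copy $v'$ by $k-d_G(v)$ parallel edges. Divide these edges into at most five numbered \emph{cables}, each of size at most $k/4$. The \emph{order} of a cable of size $\mu\ge1$ is the power of two $s$ with $\mu\le s<2\mu$.

Divide the cables with the same layer, number and order $s$ into groups of $\lceil s/8\rceil$, allowing one smaller group. Give each group an $s\times s$ square. Each cable of the group gets its own cyclic diagonal of the square, and each of its edges gets its own cell on that diagonal. The orders of the squares of one layer add up to at most $40ck+5k$. Hence these squares fit in $O(1)$ arrays of order $\lfloor k/2\rfloor$, with no two squares sharing a row or column.

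Regard each array as a corner of a $k\times k$ array, whose rows and columns are the vertices of a new $K_{k,k}$ and whose cells are its edges. If a cable edge $vv'$ has the cell $xy$, replace $vv'$ and $xy$ by $vx$ and $v'y$. The resulting graph $G^*$ is $k$-regular. It is simple because different cables at $v$ use different squares. Putting each new vertex in the layer it was made for gives width $O(k)$. Since $G\subseteq G^*$, one implication is clear.

Conversely, use a proper $k$-coloring of $G$ on both copies, and give the edges $vv'$ the colors missing at $v$. In each square, we write the colors of each cable in its cells, one cable at a time and with no repetition in a row or column. A cable of size $\mu$ is preceded by fewer than $s/8<\mu/4$ cables. So each of its cells excludes fewer than $\mu/2$ colors, and each of its colors is excluded from fewer than $\mu/2$ cells. Hall's theorem gives the required placement. Fill the rest of each corner greedily, and extend it to a Latin square by Ryser's theorem. Giving $vx$ and $v'y$ the color of the cell $xy$ yields a proper $k$-coloring of $G^*$.
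\end{proof}

From now on, after enlarging $c$, \emph{the graph $G$ is $k$-regular and has a layering of width at most $ck$}.

Call a bipartite graph on a set $V$ of $\Theta(k)$ vertices \emph{linked} if every two vertices are joined by $\Omega(k^{j-1})$ paths of length $j$, for some $j\in\{7,8\}$. In a linked graph, every $S\subseteq V$ satisfies
\begin{equation}\label{eq:expand}
|E(S,V\setminus S)|\ \ge\ \Omega(k)\min\{|S|,|V\setminus S|\}.
\end{equation}
Indeed, send one unit of flow between every two vertices, spread evenly over their paths. An edge lies on $O(k^{j-1})$ paths of length $j$ in total, so it carries $O(1)$ units, while at least $|S||V\setminus S|$ units cross the cut. In particular, all degrees are $\Omega(k)$. If $\rho$ is small in terms of $c$, then \eqref{eq:expand} survives the deletion of $O(\rho)k$ vertices and of $O(\rho)k$ edges at each vertex, with its constant at worst halved.

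\begin{lemma}\label{lem:blocks}
In polynomial time, one can partition $V(G)$ into \emph{blocks}, and each block into two \emph{sides} of size $\Theta(k)$, so that every block lies in seven consecutive layers and the edges between its two sides form a linked graph on it.
\end{lemma}

\begin{proof}
We first extract disjoint \emph{cores}. Suppose that the unused vertices of some three consecutive layers span at least $k^2/100$ edges. The regularity lemma finds among them a $\theta$-regular pair with sides of size $\Omega(k)$ and density $d=\Omega(1)$, where $\theta<d/10$. Delete the vertices adjacent to less than a fraction $d-\theta$ of the other side, and let the rest be a new core. At most a fraction $\theta$ of each side is deleted, so every core vertex has $\Omega(k)$ neighbors on the opposite side. Regularity, applied to two such neighborhoods, shows that any two core vertices on opposite sides are joined by $\Omega(k^2)$ walks of length three in the pair. Repeat this as long as possible. Each layer meets $O(1)$ cores.

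The other vertices are placed in two rounds. A vertex with at least $k/2$ neighbors in cores has $\Omega(k)$ neighbors in one side of one core, and in the first round we add it to the opposite side. Since no further core can be extracted, this leaves at most $k/25$ vertices in each layer. Each of them has at least $k/2$ neighbors among the vertices already placed, so in the second round we can add it opposite to $\Omega(k)$ of these neighbors.

Every vertex now starts $\Omega(k^2)$ walks of length two that cross between the sides of its block and end in the core. Hence two vertices on opposite sides are joined by $\Omega(k^6)$ walks of length seven, and two on the same side by $\Omega(k^7)$ walks of length eight. Only a fraction $O(1/k)$ of these walks repeat a vertex.
\end{proof}

Fix $L=O(1)$ such that every side has neighbors in at most $L$ sides.

\section{Outlines}\label{sec:outlines}

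Choose positive rational constants
\[
\eps,\quad \delta,\quad 1/q,\quad \eta,\quad 1/K,\quad 1/t
\]
in this order, each sufficiently small in terms of $c$ and its predecessors. Here $q,K,t$ are integers and $q$ divides $t$. The degree $k$ is large in terms of all of them.

We first isolate the edges that an outline must color properly. Initially, no edge is \emph{marked} and no vertex is \emph{heavy}. For any two sides, possibly equal, that are not the two sides of one block, consider the set of unmarked edges between them with no heavy endpoint. While one of these sets is nonempty and has fewer than $Kk$ edges, mark all its edges, and declare heavy every vertex incident with more than $\eta k$ marked edges.

When this stops, a \emph{pin} is an edge that is marked or has a heavy endpoint. A \emph{class} is a side without its heavy vertices. The edges between two classes, possibly equal, that are not pins form a \emph{bundle}, if there are any. A bundle is \emph{inner} if its classes come from the two sides of one block, and \emph{outer} otherwise.

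Each pair of sides is marked at most once. So a side contains at most $2LKk$ ends of marked edges, and at most $2LK/\eta$ heavy vertices. As $k$ is large, we obtain the following.
\begin{itemize}
\item Each vertex of a class is incident with at most $2\eta k$ pins, and each class contains $O(K/\eta)k$ ends of pins.
\item Every bundle has at least $Kk$ edges, and every inner bundle is linked on its two classes.
\end{itemize}

An \emph{outline} is a $k$-coloring of $G$ such that
\begin{enumerate}
\item[(O1)] touching pins have different colors, and
\item[(O2)] every class $U$ contains exactly $|U|$ ends of each color.
\end{enumerate}
Since $G$ is $k$-regular, every proper $k$-coloring is an outline.

Divide each class into \emph{types}: two vertices have the same type if they have the same value of $\lfloor d_F(v)/(\eta^2k)\rfloor$ for every bundle $F$. A class has at most $(\eta^{-2}+1)^L\le\eta K$ types. Let $\mathcal X$ consist of all bundles and, for each type, the set of pin ends in that type. Write $m_a(X)$ for the number of elements of $X$ with color $a$. An outline is \emph{balanced} if $|m_a(X)-m_b(X)|\le2$ for all $X\in\mathcal X$ and all colors $a,b$.

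\begin{lemma}\label{lem:balance}
If $G$ has an outline, then it has a balanced outline.
\end{lemma}

\begin{proof}
Choose an outline minimizing $\sum_{X\in\mathcal X}\sum_a m_a(X)^2$, and suppose that $m_a(X_0)-m_b(X_0)\ge3$ for some $X_0\in\mathcal X$. In each bundle, set aside equally many edges of colors $a$ and $b$, as many as possible. Now consider the ends of all other edges of these two colors. Pair ends of color $a$ with ends of color $b$ in three rounds, each continued as long as possible:
\begin{enumerate}
\item pair two pin ends at the same vertex;
\item pair two pin ends in the same type;
\item pair two ends in the same class.
\end{enumerate}
By (O1), the first round exhausts the ends at heavy vertices. By (O2), the third exhausts all others. Following edges and pairs alternately, we obtain closed circuits on which the colors alternate. Exchanging $a$ and $b$ on one circuit preserves (O2), and it preserves (O1) because of the first round.

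The \emph{surplus} of $X\in\mathcal X$ consists of its edges of colors $a,b$ that were not set aside, or of its ends paired in the third round. The surplus has a single color, and its size is $D=|m_a(X)-m_b(X)|$. An exchange affecting $j$ of its elements preserves $m_a(X)+m_b(X)$ and replaces $D$ by $|D-2j|\le D$. By minimality, the whole surplus of $X_0$ lies on one circuit, however the third round is performed.

Orient that circuit, and take three elements of the surplus of $X_0$. If they are edges, represent each by one of its ends, all in the same class. Two of the three ends are both heads or both tails. They have the same color and were paired in the third round, so we may swap their partners. This splits the circuit into two circuits that separate these ends, a contradiction.
\end{proof}

\begin{lemma}\label{lem:spread}
There is a positive integer $R=O(K/\eta)$ such that the following hold in every balanced outline, for every color $a$, class $U$ and bundle $F$:
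\begin{enumerate}
\item $m_a(F)=|F|/k\pm2$;
\item $U$ contains at most $R$ pin ends of color $a$;
\item only $O(\eta)|F|$ edges of $F$ touch a pin of color $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $m_a(X)$ is within $2$ of its average over the colors. This gives the first statement and, by summing over the types in $U$, the second. It also shows that a type $T$ contains at most $2\eta|T|+2$ pin ends of color $a$. Let $d_T$ be the least $F$-degree in $T$, so that all $F$-degrees in $T$ are less than $d_T+\eta^2k$. Summing over the types in the classes of $F$, we bound the number of edges in the third statement by
\[
\sum_T(2\eta|T|+2)d_T+2R\eta^2k\le4\eta|F|+O(\eta K)k=O(\eta)|F|.\qedhere
\]
\end{proof}

\section{Lifting an outline}\label{sec:lifting}

This section proves the structural result behind the algorithm.

\begin{theorem}\label{thm:lift}
The graph $G$ has a proper $k$-coloring if and only if it has an outline.
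\end{theorem}

By Lemma~\ref{lem:balance}, we may start from a balanced outline. The pins keep their colors. Of the colors on a bundle $F$, we remember only the numbers $m_a(F)$. We first share out the colors at each vertex among its bundles, so that the bundles can be treated separately. We then color the outer bundles, and finally the inner ones.

\subsection{Sharing out the colors}

For a bundle $F$ and a vertex $v$ in one of its classes, put
\[
\begin{array}{lll}
\lambda_F=1, & p_F(v)=d_F(v)/k+\eps, & \text{if $F$ is outer,}\\[2pt]
\lambda_F=(1-\sqrt\eps)/2, & p_F(v)=\lambda_Fd_F(v)/k, & \text{if $F$ is inner.}
\end{array}
\]
Note that $p_F(v)=\Omega(1)$ in the second case. Number the outer bundles from $[2L]$ so that bundles with a common class get different numbers. At $v$, each bundle $F$ of its class receives two subintervals of $[0,1)$.
\begin{itemize}
\item Its \emph{reserve interval} is $[(i-1)\eps,i\eps)$ if $F$ is outer and has number $i$, and is $[2L\eps,2L\eps+p_F(v))$ if $F$ is inner.
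\item Its \emph{work interval} has length $p_F(v)$.
\end{itemize}
We choose all intervals at $v$ to be pairwise disjoint. This is possible because the length needed is at most $3L\eps+1-\sqrt\eps\,d_H(v)/k\le1$, where $H$ is the inner bundle at $v$. Every interval has length at least $\eps$.

Fix a table $\tau\colon[q]\times[q]\to[0,1)$ with the following property. Take at most three distinct rows, and an interval for each. Then the fraction of columns in which all these rows have their entries in the respective intervals is within $\delta^2$ of the product of the lengths. The same holds with rows and columns exchanged. For large $q$, a random table has this property, by Chernoff's inequality and a union bound over intervals with endpoints on a grid of mesh $\delta^3$. For our intervals, the relative error is at most $\delta^2/\eps^3\le\delta/10$.

Split the colors into \emph{palettes} $Z_1,\ldots,Z_q$ of size $k/q\pm1$, one for each column. Let every non-heavy vertex $v$ choose a row $r(v)$, uniformly and independently. For a bundle $F$ and a column $x$, let $P_x=P_x(F)$ be the set of vertices $v$ in the classes of $F$ such that $\tau(r(v),x)$ lies in the work interval of $F$ at $v$. Define $Q_x=Q_x(F)$ in the same way from the reserve intervals. For fixed $x$, all these sets, over all bundles, are pairwise disjoint.

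Next, using its own independent random number, each edge $uv\in F$ joins one of the sets $F_0,F_1,\ldots,F_q$. If $r(u)\ne r(v)$ and $u,v\in P_x$, it joins $F_x$ with probability
\[
\frac{(1-3\delta)\lambda_F}{q\,p_F(u)\,p_F(v)}.
\]
With all the remaining probability it joins $F_0$. When $r(u)\ne r(v)$, the displayed probabilities add up to $(1\pm\delta/10)(1-3\delta)\lambda_F\le1$.

\begin{lemma}\label{lem:random}
Some outcome satisfies the following for every bundle $F$, every vertex $v$ of its classes, and all $x,y,z\in[q]$.
\begin{enumerate}
\item[(R1)] $\Delta(F_x)\le(1-\delta)k/q$ and $|F_x|=(1-3\delta\pm\delta)\lambda_F|F|/q$.
\item[(R2)] $d_{F_0}(v)\le(1-\lambda_F)d_F(v)+5\delta k$, and at most $\delta k$ neighbors of $v$ in $F$ choose the row $r(v)$.
\item[(R3)] If $F$ is outer and $x\ne y$, then at least $\eps^2|F|/(2q)$ edges of $F_y$ have both endpoints in $Q_x$.
\end{enumerate}
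If $F$ is inner, then it also satisfies the following.
\begin{enumerate}
\item[(R4)] $Q_x$ has $\lambda_F|F|/k\pm\delta k$ vertices in each class, and $|Q_x\cap Q_y\cap Q_z|=\Omega(k)$.
\item[(R5)] For $S\in\{P_x,Q_x\}$, we have $\sum_{w\in S:\,vw\in F_0}1/p_F(w)=(1\pm O(\sqrt\eps))\,p_F(v)k$.
\item[(R6)] The graphs $F_0[P_x]$ and $F_0[Q_x\cap Q_y]$ are linked.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $F$. Once $r(v)$ is fixed, the neighbors of $v$ contribute independently to the degree in (R1) and to the quantities in (R2) and (R5). The expected degree of $v$ in $F_x$ is at most $(1-2\delta)k/q$, since $\lambda_Fd_F(v)\le p_F(v)k$. An edge at $v$ joins $F_0$ with probability $1-\lambda_F\pm4\delta$, and its other endpoint chooses $r(v)$ with probability $1/q$. The sum in (R5) has mean $(1/2\pm O(\sqrt\eps))d_F(v)$. The quantities in (R4) are sums of independent indicators, whose means are given by the table. By bounded differences, each of these assertions fails with probability exponentially small in $k$.

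For (R6), fix two vertices and their rows. They are joined in $F$ by $\Omega(k^{j-1})$ paths of length $j$. With probability $\Omega(1)$, such a path has all its interior vertices in the required set and all its edges in $F_0$. The row of another vertex, or the random number of an edge at one of the two fixed vertices, affects $O(k^{j-2})$ paths. Each of the $O(k^2)$ other edges affects $O(k^{j-3})$ paths. So the failure probability is again exponentially small in $k$. Altogether, there are only polynomially many assertions of these kinds for $F$.

There remain $|F_x|$ and the count in (R3). Their means are $(1-3\delta\pm\delta/2)\lambda_F|F|/q$ and at least $(1-4\delta)\eps^2|F|/q$, respectively. Each is a sum of indicators over the edges of $F$, and the indicators of disjoint edges are independent. Each variance is thus at most $2k|F|\le2|F|^2/K$. We apply Chebyshev's inequality, recalling that $K$ is large in terms of $q$ and $\delta$.

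In total, some assertion about $F$ fails with probability at most $1/(8L)$. This event depends only on the rows chosen in the classes of $F$ and on the random numbers of its edges. At most $2L$ other bundles share a class with $F$, so the Local Lemma applies.
\end{proof}

Fix such an outcome. It provides a first partial coloring of every bundle.

\begin{lemma}\label{lem:approx}
Every bundle $F$ contains edge-disjoint matchings $M_1,\ldots,M_k$ such that:
\begin{enumerate}
\item if $a\in Z_x$, then $M_a\subseteq F_x$, and no edge of $M_a$ touches a pin of color $a$;
\item $(1-6\delta)\lambda_F|F|/k\le|M_a|\le(1-\delta)\lambda_F|F|/k$ for every color $a$;
\item each vertex is incident with at most $\delta k$ edges of $F\setminus F_0$ that lie in no $M_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R1) and Vizing's theorem, $F_x$ splits into $|Z_x|$ matchings whose sizes differ by at most one. Since $|F|/k\ge K$, these sizes lie between $(1-5\delta)\lambda_F|F|/k$ and $(1-\delta)\lambda_F|F|/k$.

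Say that an edge \emph{clashes} with $a$ if it touches a pin of color $a$. A pair $(M,a)$ is \emph{bad} if more than $\delta|M|$ edges of the matching $M$ clash with $a$. By Lemma~\ref{lem:spread}, each color is in $O(\eta/\delta)k$ bad pairs. The same holds for each matching, because an edge clashes with at most $4\eta k$ colors.

Assign the colors of $Z_x$ to the matchings by a random bijection. The expected number of bad pairs used is $O(\eta/\delta)k$. At each vertex, the expected number of edges clashing with their own color is at most $4\eta k$. By Markov's inequality and bounded differences for permutations, some bijection uses $O(\eta/\delta)k$ bad pairs and has at most $5\eta k$ such edges at every vertex.

While a bad pair $(M,a)$ is used, choose a used pair $(M',b)$ such that neither $(M,b)$ nor $(M',a)$ is bad, and exchange the two colors. Such a pair exists because $O(\eta/\delta)k<|Z_x|$. There are $O(\eta/\delta)k$ exchanges, and each affects at most two edges at a vertex. Finally, delete all edges that clash with their own color. Each matching loses at most a fraction $\delta$ of its edges. Over all palettes, each vertex loses $O(q\eta/\delta)k\le\delta k$ edges.
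\end{proof}

\subsection{Outer bundles}

\begin{lemma}\label{lem:outer}
Every outer bundle $F$ has a proper $k$-coloring with exactly $m_a(F)$ edges of each color $a$, in which every edge of color $a\in Z_x$ has its endpoints in $P_x\cup Q_x$ and touches no pin of color $a$.
\end{lemma}

\begin{proof}
Give color $a$ to the matching $M_a$ of Lemma~\ref{lem:approx}. Each color is then short of $m_a(F)$ by between $0$ and $7\delta|F|/k$ edges. At most $6\delta|F|$ edges are uncolored, and at most $6\delta k$ of them meet any one vertex.

In each step, take an uncolored edge $e$ and a color $a\in Z_x$ that is still short. There are at least $\eps^2q/2$ columns $y\ne x$ such that both endpoints of $e$ lie in $Q_y$. This holds even if the endpoints chose the same row, since their reserve intervals coincide. A \emph{candidate} is an edge of $F_y$, for such a column $y$, with both endpoints in $Q_x$. By (R3), there are at least $\eps^4|F|/4$ candidates.

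We will choose a candidate $f$ that still has its initial color $b$, give color $a$ to $f$ and color $b$ to $e$, and call both edges \emph{new}. Then $a$ gains one edge, and all other counts are unchanged. Initial colors from $Z_x$ occur only inside $P_x$, which is disjoint from $Q_x$, and likewise for $y$. So a conflict can arise only with a pin or an earlier new edge.

A vertex is \emph{busy} if it has at least $\sqrt\delta\,k$ new edges, and a color is \emph{busy} if it has at least $\sqrt\delta\,|F|/k$ new edges. We never choose an edge $f$ whose color or one of whose endpoints is busy. Together with the initial bounds, this ensures that a vertex never has more than $2\sqrt\delta\,k$ new edges, and a color never more than $2\sqrt\delta\,|F|/k$. There are at most $12\delta|F|$ new edges in all. Hence there are $O(\sqrt\delta)|F|/k$ busy vertices and $O(\sqrt\delta)k$ busy colors.

We discard the candidates that
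\begin{itemize}
\item were initially uncolored or are already new;
\item have a busy endpoint;
\item touch a pin or a new edge of color $a$; or
\item have a color that is busy, or that appears on a pin or new edge touching $e$.
\end{itemize}
Each item discards $O(\sqrt\delta)|F|$ candidates. For the third we use Lemma~\ref{lem:spread}. The fourth concerns $O(\sqrt\delta)k$ colors, each initially on at most $|F|/k$ edges. Since $\delta$ is small in terms of $\eps$, some candidate remains, and the step can be performed.
\end{proof}

\subsection{Inner bundles}

\begin{proof}[\bf Proof of Theorem~\ref{thm:lift}]
Color every outer bundle by Lemma~\ref{lem:outer}. For each $x$, the sets $P_x(F)\cup Q_x(F)$ are pairwise disjoint, so all edges outside the inner bundles are now properly colored. Different inner bundles have no common vertex. It therefore suffices to extend the coloring to one inner bundle $H$, with classes $U$ and $W$. From now on, $p$, $\lambda$, $P_x$ and $Q_x$ refer to $H$, and $H_0$ is its set $F_0$. Put $\rho=\eps^{1/4}$.

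Let $V_a$ be the set of vertices of $U\cup W$ at which color $a$ is missing. Each vertex $v$ lies in exactly $d_H(v)$ of these sets. We have kept the colors of the pins and the counts on the outer bundles, so (O2) gives
\begin{equation}\label{eq:free}
|V_a\cap U|=|V_a\cap W|=m_a(H)=|H|/k\pm2.
\end{equation}
For $a\in Z_x$, the set $V_a$ contains every vertex of $P_x\cup Q_x$ that has no pin of color $a$. Our task is to split $H$ into perfect matchings of the sets $V_a$.

We begin by finding groups of colors that are all missing on a common set. Partition $U\cup W$ into $O(R/\eta)$ parts, each containing at most $4\eta k$ pin ends. The \emph{signature} of a color is the set of parts in which it has a pin end. Sort each palette by signature, and cut it into $t/q$ consecutive groups of nearly equal size. This gives groups $Y_1,\ldots,Y_t$ of size $k/t\pm2$.

As $t$ is large, at most $q\,2^{O(R/\eta)}\le\eta t$ groups contain more than one signature. The part containing a vertex $v$ occurs in the signatures of at most $4\eta k$ colors. Hence the colors of the pins at $v$ belong to only $O(\eta)t$ groups. Also, the pins with colors in $Y_i$ meet at most $2R|Y_i|\le\eta k$ vertices of $U\cup W$.

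For $Y_i\subseteq Z_x$, delete these vertices from $Q_x$. Then delete further vertices from one class until equally many remain in $U$ and $W$, and call the resulting set $C_i$. By (R4), we delete $O(\delta)k$ vertices in all. In the second deletion we choose among $\Omega(k)$ vertices, and we take those deleted least often so far. In this way, each vertex is deleted for only $O(\delta)t$ groups.

Write $C(a)=C_i$ for $a\in Y_i$; thus $C(a)\subseteq V_a$. By the property of the table, a vertex $v$ lies in $C(a)$ for $(1\pm O(\delta))p(v)k$ colors $a$. Let $\nu(uv)$ be the number of colors $a$ with $u,v\in C(a)$. Then
\begin{equation}\label{eq:nu}
\nu(uv)=(1\pm O(\delta))\,p(u)p(v)k\qquad\text{if }r(u)\ne r(v).
\end{equation}
If $r(u)=r(v)$, we still have $\nu(uv)=\Omega(k)$, since the two reserve intervals start at the same point.

We prove two properties.
\begin{enumerate}
\item The graph $H$ contains edge-disjoint perfect matchings of the sets $V_a\setminus C(a)$, for $a\in[k]$, such that the graph $H'$ of unused edges differs from $H_0$ in $O(\rho)k$ edges at each vertex.
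\item The graph $H'$ splits into graphs $J_1,\ldots,J_t$, where $J_i$ is $|Y_i|$-regular on $C_i$.
\end{enumerate}
K\"onig's theorem then colors each $J_i$ with the colors of $Y_i$, which completes the coloring of $H$.

\medskip
\emph{Proof of Property 1.}
Start with the matchings $M_a$ of Lemma~\ref{lem:approx}, and let $H'$ always denote the currently unused edges. The vertices of $M_a$ lie in $V_a\setminus C(a)$. Call the other vertices of this set \emph{exposed} for $a$. By \eqref{eq:free} and (R4), each color has equally many exposed vertices in $U$ and $W$, and this number is at most
\[
(1-2\lambda)|H|/k+O(\delta)k=O(\sqrt\eps)k.
\]
By (R2) and Lemma~\ref{lem:approx}, each vertex $v$ is exposed for at most $(1-2\lambda)d_H(v)+O(\delta)k=O(\sqrt\eps)k$ colors.

We repeatedly augment some $M_a$ along a path that alternates between $H'$ and $M_a$ and joins two exposed vertices. A vertex is now \emph{busy} if it has been on at least $\rho k$ paths. Our paths will have length $O(1)$ and no busy interior vertex. There are $O(\sqrt\eps)k^2$ paths, so there are always $O(\rho)k$ busy vertices. Each vertex is on at most $2\rho k$ paths, so $H'$ always differs from $H_0$ in $O(\rho)k$ edges at each vertex.

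Let $u\in U$ and $w\in W$ be exposed for $a\in Z_x$. Let $N$ consist of the edges of the current matching $M_a$ whose endpoints lie in $P_x$ and are not busy. Then $V(N)$ contains all but $O(\rho)k$ vertices of $P_x$. Form a digraph on $N$, with an arc from $f$ to $f'$ whenever the endpoint $v$ of $f$ in $U$ is adjacent in $H'$ to the endpoint $v'$ of $f'$ in $W$. Give this arc weight $1/(p(v)p(v')k)\ge1/k$. By (R5), every element of $N$ has incoming and outgoing weight $1\pm O(\rho)$.

Let $S\subseteq N$ and $s=\min\{|S|,|N\setminus S|\}$. By (R6), the graph $H'[V(N)]$ satisfies \eqref{eq:expand}, so the arcs between $S$ and $N\setminus S$ have total weight $\Omega(s)$. The weights in the two directions differ by $O(\rho)s$. Hence the arcs leaving $S$ have weight $\Omega(s)$, and they reach $\Omega(s)$ elements outside $S$.

By (R5), both $u$ and $w$ have $\Omega(k)$ neighbors in $V(N)$ in the graph $H'$. Start a breadth-first search from the elements of $N$ containing a neighbor of $u$. Until it reaches an element containing a neighbor of $w$, it gains $\Omega(k)$ elements in each step. It therefore stops after $O(1)$ steps, a bound that depends only on $c$ once $\rho$ is small. This gives the next augmenting path.

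\medskip
\emph{Proof of Property 2.}
By Property~1, every vertex satisfies
\begin{equation}\label{eq:degree}
d_{H'}(v)=\sum_{i:\,v\in C_i}|Y_i|.
\end{equation}
Let each edge $uv\in H'$ independently make a first and a second choice among the indices $i$ with $u,v\in C_i$, each time choosing $i$ with probability $|Y_i|/\nu(uv)$. Let $J_i$ consist of the edges with first choice $i$. For $i<j$, define a digraph $D_{ij}$ on $C_i\cap C_j$ by directing the edges with choices $(i,j)$ from $U$ to $W$, and those with choices $(j,i)$ from $W$ to $U$.

By (R2), (R5) and \eqref{eq:nu}, a vertex of $C_i$ has expected degree $(1\pm O(\rho))|Y_i|$ in $J_i$. By (R6), the graph $H'[C_i\cap C_j]$ satisfies \eqref{eq:expand}. Each of its edges between a set $S$ and the complement becomes an arc of $D_{ij}$ leaving $S$ with probability $\Omega(1/t^2)$. There are $O(k)^s$ cuts whose smaller part has size $s$. By Chernoff's inequality and a union bound, we can thus fix the choices so that:
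\begin{itemize}
\item $d_{J_i}(v)=(1\pm O(\rho))|Y_i|$ for all $i$ and all $v\in C_i$;
\item in each $D_{ij}$, every set $S$ has at least $\Omega(k/t^2)\min\{|S|,|(C_i\cap C_j)\setminus S|\}$ outgoing arcs.
\end{itemize}

It remains to correct the degrees. Define the error $\phi_i(v)$ to be $d_{J_i}(v)-|Y_i|$ on $C_i\cap U$, the negative of this expression on $C_i\cap W$, and zero elsewhere. Then $|\phi_i(v)|=O(\rho k/t)$. We have $\sum_i\phi_i(v)=0$ by \eqref{eq:degree}, and $\sum_v\phi_i(v)=0$ because $|C_i\cap U|=|C_i\cap W|$. We claim that there are integer functions $g_{ij}=-g_{ji}$, supported on $C_i\cap C_j$, with
\begin{equation}\label{eq:g}
\sum_jg_{ij}(v)=\phi_i(v),\qquad\sum_vg_{ij}(v)=0,\qquad|g_{ij}(v)|=O(\rho k/t^2).
\end{equation}

We first find real functions. Let $t(v)=\Omega(t)$ be the number of sets $C_i$ containing $v$. Put $h_{ij}(v)=(\phi_i(v)-\phi_j(v))/t(v)$ on $C_i\cap C_j$, and zero elsewhere. These functions satisfy the first and third conditions. Their sums $s_{ij}=\sum_vh_{ij}(v)$ are antisymmetric, have absolute value $O(\rho k^2/t^2)$, and satisfy $\sum_js_{ij}=0$. Let $\mu_{ijl}$ be the uniform probability distribution on $C_i\cap C_j\cap C_l$, a set of size $\Omega(k)$ by (R4). Define
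\[
g_{ij}=h_{ij}-\frac1t\sum_{l=1}^t(s_{ij}+s_{jl}+s_{li})\,\mu_{ijl}.
\]
The subtracted function has sum $s_{ij}$ and values $O(\rho k/t^2)$. Its terms change sign when $j$ and $l$ are exchanged, so it vanishes when summed over $j$. Hence \eqref{eq:g} holds.

Now round the values to integers, keeping antisymmetry and supports. For each $v$, fix $l$ with $v\in C_l$. For every $i\ne l$ with $v\in C_i$, restore the first condition by changing $g_{il}(v)=-g_{li}(v)$ by at most $t$. The condition for $l$ follows by summation. The sums $s'_{ij}=\sum_vg_{ij}(v)$ are now integers of absolute value $O(tk)$, with $\sum_js'_{ij}=0$. For each $1<i<j$, take an integer function with sum $s'_{ij}$, spread as evenly as possible on $C_1\cap C_i\cap C_j$. Subtract it from $g_{1i}$, $g_{ij}$ and $g_{j1}$, keeping antisymmetry. This preserves the first condition. It gives the second for $i,j>1$, and therefore for all $i,j$. Each value has changed by $O(t^2)$ in total, so the claim follows as $k$ is large.

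Fix $i<j$. By \eqref{eq:g}, and since $\rho$ is small, every set $S$ has at least $\sum_{v\in S}g_{ij}(v)$ outgoing arcs in $D_{ij}$. By max-flow min-cut, $D_{ij}$ has a set of arcs in which outdegree minus indegree equals $g_{ij}(v)$ at every $v$. Move the corresponding edges to their second choice. This decreases $\phi_i$ by $g_{ij}$ and $\phi_j$ by $g_{ji}$. The digraphs $D_{ij}$ use disjoint sets of edges, so we can do this for all pairs. By \eqref{eq:g}, all errors vanish. This proves Property~2 and the theorem.
\end{proof}

\section{Our algorithm}\label{sec:algorithm}

We now decide whether an outline exists. In this section, hidden constants may also depend on the parameters of Section~\ref{sec:outlines}, all of which are determined by $c$.

Regard each heavy vertex as a class by itself. Let $\Pi$ be the set of all pins, and call the set of pins between two given classes, if nonempty, a \emph{packet}. Each layer meets $O(1)$ classes, and each class has $O(1)$ packets and bundles. A \emph{plan} assigns a nonnegative integer $m_a(X)$ to every color $a$ and every packet or bundle $X$, so that:
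\begin{enumerate}
\item[(A1)] $\sum_am_a(X)=|X|$;
\item[(A2)] for each $a$, taking $m_a(X)$ edges from every $X$ gives exactly $|U|$ ends in each class $U$, of which at most $R$ are pin ends;
\item[(A3)] $m_a(F)=|F|/k\pm2$ for every bundle $F$.
\end{enumerate}
A coloring of a set of pins \emph{respects} the plan if it is proper and uses each color $a$ at most $m_a(X)$ times in each packet $X$.

A balanced outline gives a plan and a coloring of $\Pi$ that respects it, by Lemma~\ref{lem:spread}. Conversely, such a coloring of $\Pi$ meets all the packet counts exactly, by (A1). Coloring the bundles arbitrarily with the prescribed counts then gives an outline. By Lemma~\ref{lem:balance} and Theorem~\ref{thm:lift}, we conclude that
\begin{equation}\label{eq:plan}
\chi'(G)=k\quad\Longleftrightarrow\quad\text{some coloring of $\Pi$ respects some plan.}
\end{equation}
A layer may still meet $\Theta(k)$ pins, arranged arbitrarily. The next lemma leaves only pins that are covered by a few vertices.

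\begin{lemma}\label{lem:kernel}
In polynomial time, one can find a set $\Pi'\subseteq\Pi$ and a vertex cover $B$ of $\Pi'$ with $O(1)$ vertices in each layer, such that every plan respected by a coloring of $\Pi'$ is also respected by a coloring of $\Pi$.
\end{lemma}

\begin{proof}
Start with $\Pi'=\Pi$. For a packet $X$, let $s(X)$ be the minimum number of edges of $X\cap\Pi'$ left after deleting at most $2R$ vertices. As $R$ is constant, this is computable in polynomial time. While some packet $X$ has a pin $e=uv$ in $\Pi'$ with
\[
s(X)>R\,(d_{\Pi'}(u)+d_{\Pi'}(v)),
\]
remove $e$ from $\Pi'$.

To see that a removal is safe, take a coloring of $\Pi'-e$ that respects a plan. By (A1), some color $a$ is used fewer than $m_a(X)$ times in $X$. By (A2), it appears at no more than $2R$ vertices in the classes of $X$. At least $s(X)$ edges of $X\cap\Pi'$ avoid these vertices. Each color occurs at most $R$ times in $X$, so one of these edges, say $f\ne e$, has a color $b$ that appears at neither $u$ nor $v$. Give color $a$ to $f$ and color $b$ to $e$. The new coloring respects the plan.

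When the removals stop, every edge of $X\cap\Pi'$ has an endpoint of degree at least $s(X)/(2R)$ in $\Pi'$. For each packet, choose a vertex set attaining $s(X)$, and let $B_0$ be the union of these sets. Then at most $s(X)$ edges of $X\cap\Pi'$ avoid $B_0$.

For each $X$ with $s(X)>0$, consider the edges of $\Pi'$ that avoid $B_0$ and belong to packets $X'$ with $s(X')\le s(X)$. Only $O(s(X))$ of them meet the classes of $X$. So only $O(1)$ vertices of these classes are incident with at least $s(X)/(4R)$ of them. Let $B_1$ consist of $B_0$ and these vertices, over all $X$. It has $O(1)$ vertices in each layer, so every vertex has at most $h=O(1)$ neighbors in $B_1$.

If some edges of $\Pi'$ avoid $B_1$, choose one whose packet $X$ has the largest value $s(X)$. This value is positive. By its maximality and the definition of $B_1$, both endpoints of the edge have degree less than $h+s(X)/(4R)$ in $\Pi'$. It follows that $s(X)<4Rh$. Hence every packet has fewer than $4Rh$ edges in $\Pi'$ that avoid $B_1$. Adding their endpoints to $B_1$ gives $B$.
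\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:layers}]
Let $k$ be the maximum degree. By Vizing's theorem, it suffices to decide whether a proper $k$-coloring exists. The preceding arguments require $k$ to exceed a threshold that depends only on $c$. Below it, each layer meets a bounded number of edges, and dynamic programming over their colorings solves the problem. Above it, apply Lemmas~\ref{lem:regular} and~\ref{lem:blocks}, compute the pins and bundles, and apply Lemma~\ref{lem:kernel}. By \eqref{eq:plan}, we must decide whether some coloring of $\Pi'$ respects some plan.

Partition the vertices outside $B$ into \emph{twin sets}, according to their class and their neighborhood in $\Pi'$. These neighborhoods lie in $B$, so each class has $O(1)$ twin sets. If $z\in B$ is adjacent in $\Pi'$ to a twin set $T$, call the $|T|$ edges between them a \emph{star}. An edge of $\Pi'$ inside $B$ is a star by itself. The stars partition $\Pi'$, and each lies in one packet.

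For each star $\sigma$ and color $a$, introduce $y_a(\sigma)\in\{0,1\}$, recording whether $a$ appears on $\sigma$. We impose two conditions:
\begin{enumerate}
\item[(A4)] $\sum_ay_a(\sigma)=|\sigma|$;
\item[(A5)] each color $a$ appears on at most one star at each vertex of $B$, on at most $|T|$ stars at each twin set $T$, and on at most $m_a(X)$ stars in each packet $X$.
\end{enumerate}
These are necessary for a coloring of $\Pi'$ that respects the plan. They are also sufficient. For a twin set $T$, form the bipartite graph joining each star $\sigma$ at $T$ to the colors $a$ with $y_a(\sigma)=1$. Its degrees are at most $|T|$, with equality at the stars. By K\"onig's theorem, its edges can be properly labeled by the vertices of $T$. If $\sigma a$ gets label $v$, give color $a$ to the edge of $\sigma$ at $v$. Together with the colors prescribed inside $B$, this gives a coloring that respects the plan.

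It remains to solve (A1)--(A5). Each color $a$ must choose a vector with coordinates $m_a(X)$ and $y_a(\sigma)$. Every coordinate has $O(1)$ possible values, by (A2) and (A3). Assign each coordinate to a layer that meets one of its edges, so that each layer gets $O(1)$ coordinates. Conditions (A2), (A3) and (A5) constrain one vector at a time, in the same way for all colors. Each constraint involves coordinates from at most $w=O(1)$ consecutive layers. Conditions (A1) and (A4) prescribe the sum of one coordinate over all colors.

For each window of $w$ consecutive layers, consider vectors restricted to its coordinates. There are $O(1)$ such vectors, and hence $(k+1)^{O(1)}$ multisets of $k$ of them. List the multisets that satisfy all conditions within the window. A solution exists if and only if we can choose one multiset for each window so that consecutive choices induce the same multiset on their common coordinates. Indeed, given such choices, we match equal restrictions and extend the $k$ vectors from one window to the next. This is a reachability problem in a digraph of polynomial size.
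\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
The chromatic index of a graph is the maximum over its components. In each component with an edge, run a breadth-first search from every vertex and keep the narrowest layering. By Lemma~\ref{lem:bfs}, Theorem~\ref{thm:layers} applies with $c=3$.
\end{proof}

\section{\textsc{Chromatic Index} on circle graphs is an open problem}\label{sec:open}

Together with the NP-completeness of \textsc{MaxCut}~\cite{Source}, Theorem~\ref{thm:main} completes the row of permutation graphs in Johnson's table. It also covers the \textsc{Chromatic Index} entries for circular-arc and proper circular-arc graphs, and those for the subclasses of interval graphs and cographs.

A natural next row is that of circle graphs, the intersection graphs of chords of a circle, which include all permutation graphs. Theorem~\ref{thm:layers} does not apply to them. Every tree is a circle graph, and a tree of maximum degree $\Delta$ and diameter four can have $\Delta^2+1$ vertices. Every layering of such a tree has at most five nonempty layers, and so has width greater than $\Delta^2/5$. Trees themselves are easy to color, but the example shows that a vertex of a circle graph need not lie in any dense block. We leave the complexity of \textsc{Chromatic Index} on circle graphs open.

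A structural question also remains. If $\chi'(G)=\Delta+1$ for a permutation graph $G$, must $G$ have an overfull subgraph, that is, a subgraph with $s$ vertices and more than $\Delta\lfloor s/2\rfloor$ edges? A positive answer would give a much faster algorithm than ours.

\end{document}
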